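\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb,enumerate,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\CP{\mathbb{CP}}
\newcommand\di{\partial}
\newcommand\dibar{\bar\partial}
\newcommand\Spin{\mathrm{Spin}}

\begin{document}

\begin{center}
{\bf\LARGE Complete stable minimal surfaces of finite\\[1mm] topology in the Euclidean four-space}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{0.7cm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
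We prove that every complete orientable stable minimal surface of finite topological type in $\R^4$ is a complex
curve for some orthogonal complex structure. Micallef showed this in 1984 for parabolic surfaces; we remove his
assumption on the conformal type. The conclusion also holds for surfaces of arbitrary topology having an annular end,
a parabolic end, or flux contained in a hyperplane. Furthermore, a complete minimal surface of finite topological type
and finite index in $\R^4$ is a complex curve or has finite total curvature, and such a surface in $S^4$ is compact.
The proof uses the $\dibar$-equation in the line bundles determined by the two twistor lifts of the surface.

\vspace*{0.2cm}
\noindent{\bf Keywords}\hspace*{0.1cm} stable minimal surface, superminimal surface, twistor lift, Morse index,
bordered Riemann surface

\vspace*{0.1cm}
\noindent{\bf MSC (2020):}\hspace*{0.1cm} Primary 53A10, 53C28. Secondary 53C42, 30F30.

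\vspace*{0.1cm}
}
\end{quote}

\section{Introduction}\label{sec:intro}

The plane is the only complete orientable stable minimal surface in $\R^3$. This was proved around 1980 by
do Carmo and Peng \cite{dCP}, Fischer-Colbrie and Schoen \cite{FCS}, and Pogorelov \cite{Pogorelov}.
In $\R^4$ there are many more examples, since complex curves in $\C^2$ minimise area. From the viewpoint of twistor
theory, complex curves are the {\em superminimal surfaces} of $\R^4$, that is, the minimal surfaces one of whose two
twistor lifts is horizontal; see Bryant \cite{Bryant}, Friedrich \cite{Friedrich}, and Sect.\ \ref{sec:lifts}.
This paper concerns the question whether they are the only complete orientable stable minimal surfaces in $\R^4$.

Let $X$ be either $\R^4$ or the unit sphere $S^4$, and let $\kappa\in\{0,1\}$ be its curvature. All surfaces are
assumed to be connected. Given a minimal immersion $f:M\to X$ with second fundamental form $B$ and normal connection
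$\nabla$, the second variation of area along a smooth compactly supported normal field $s$ equals
\begin{equation}\label{eq:Q}
	Q(s)=\int_M \Bigl(|\nabla s|^2-|B\cdot s|^2-2\kappa|s|^2\Bigr)\,dA .
\end{equation}

\begin{definition}\label{def:stable}
The immersion $f$ is {\em stable} on an open set $U\subset M$ if $Q(s)\ge 0$ for all $s$ with compact support in $U$,
and it is {\em stable} if this holds for $U=M$. Its {\em index} is the supremum of the dimensions of spaces of compactly
supported normal fields on which $Q$ is negative definite. A map $f$ from a Riemann surface to $\R^4$ is said to be
{\em holomorphic} if it is holomorphic with respect to some constant orthogonal complex structure on $\R^4$,
of either orientation.
\end{definition}

In 1984, Micallef \cite[Theorem I]{Micallef} proved that a complete stable conformal minimal immersion $f:M\to\R^4$ is
holomorphic provided that the Riemann surface $M$ is {\em parabolic}. This includes surfaces of finite total
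curvature and those of quadratic area growth. He also reached the same conclusion under assumptions on the Gauss map.
Whether parabolicity is needed has, to our knowledge, remained open, even when $M$ is the disc.
Later progress has mainly concerned parabolic surfaces in $\R^n$. Arezzo, Micallef, and Pirola \cite{AMP} found
nonholomorphic stable surfaces of finite total curvature in high dimension. Fraser and Schoen \cite{FS} proved
holomorphicity of genus one surfaces of finite total curvature all of whose finite coverings are stable.
Most recently, Sagman and Thalmaier \cite{ST} proved it for stable minimal immersions $\C\to\R^n$ and for a further class of
genus zero surfaces.

Nonparabolic surfaces are far from exceptional. Every bordered Riemann surface is the conformal structure of
a complete complex curve in $\C^2$ (Alarc\'on and Forstneri\v c \cite{AF}), and also of many complete minimal surfaces in
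$\R^4$ which are not complex curves (Alarc\'on et al.\ \cite{ADFL}).

Our main result answers the question for surfaces of finite topological type. It is proved in Sect.\ \ref{sec:proof}.

\begin{theorem}\label{th:main}
Let $M$ be an open Riemann surface of finite topological type. Every complete stable conformal minimal immersion
$f:M\to\R^4$ is holomorphic.
\end{theorem}

No assumption is made on the conformal type, the curvature, the area growth, or properness.

Theorem \ref{th:main} is a special case of a result on surfaces of arbitrary topology, for which we need some terminology.
An {\em end} of $M$ is a component, with noncompact closure, of the complement of a smoothly bounded compact set
(possibly empty). An end $U$ is {\em annular} if $\overline U$ is diffeomorphic to $S^1\times[0,\infty)$.
It is {\em parabolic} if there are smooth compactly supported functions $\theta_n:M\to[0,1]$ such that
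$\theta_n=1$ on any given compact set for all large $n$, and
\begin{equation}\label{eq:parabolic}
	\lim_{n\to\infty}\int_U|d\theta_n|^2\,dA=0.
\end{equation}
In particular, a parabolic surface is a parabolic end of itself.
Let $\rho$ denote the distance from a fixed point of $M$ in the induced metric. A function $\phi$ on $M$ has
{\em at most linear growth} if $|\phi|/(1+\rho)$ is bounded. The {\em flux} of $f:M\to \R^4$ along a closed curve
$\gamma$ is the vector $\int_\gamma d^cf\in\R^4$, where $d^c=i(\dibar-\di)$.

\begin{theorem}\label{th:general}
Let $M$ be an open Riemann surface and $f:M\to\R^4$ be a complete stable conformal minimal immersion.
Each of the following conditions implies that $f$ is holomorphic.
\begin{enumerate}[\rm (a)]
\item $M$ has an annular end.
\item $M$ has a parabolic end.
\item $M$ carries a nonconstant holomorphic function of at most linear growth.
\item The flux vectors of $f$ do not span $\R^4$.
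\end{enumerate}
Conversely, if $f$ is holomorphic then {\rm (c)} and {\rm (d)} hold.
\end{theorem}

Part (b) contains Micallef's theorem. The next corollary shows in particular that, in $\R^4$, the covering
stability condition of Fraser and Schoen characterises complex curves without any restriction on the genus or the total
curvature.

\begin{corollary}\label{cor:main}
A complete stable conformal minimal immersion $f:M\to\R^4$ is holomorphic if
\begin{enumerate}[\rm (i)]
\item $M$ has finite genus and its space of ends is at most countable, or
\item the lift of $f$ to every finite covering of $M$ is stable.
\end{enumerate}
\end{corollary}

Fischer-Colbrie \cite{FC} proved that a complete orientable minimal surface in $\R^3$ has finite index if and only if it
has finite total curvature. Our argument can be localised to an annular end, and it gives the following
four-dimensional analogue.

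\begin{theorem}\label{th:index}
Let $M$ be a surface of finite topological type, not necessarily orientable.
\begin{enumerate}[\rm (a)]
\item A complete minimal immersion $f:M\to\R^4$ has finite index if and only if it has finite total curvature,
or $M$ is orientable and $f$ is holomorphic.
\item A complete minimal immersion $f:M\to S^4$ has finite index if and only if $M$ is compact.
\end{enumerate}
\end{theorem}

The fact that finite total curvature implies finite index, and the parabolic case of (a), go back to
Nayatani \cite{Nayatani}. Part (b) shows that the complete superminimal surfaces in $S^4$ parameterised by
bordered Riemann surfaces, constructed in \cite{ForstnericCY}, have infinite index, although they may lie in an
arbitrarily small ball.

Our approach has two features in common with Forstneri\v c's construction \cite{ForstnericH4} of proper superminimal surfaces of given
conformal types in the hyperbolic four-space. He replaces the surface by its twistor lift to $\CP^3$ and
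uses the freedom to deform holomorphic data along a boundary circle of a bordered Riemann surface. The basic move in
these Riemann-Hilbert deformations is multiplication by a high power of a boundary coordinate. We use twistor lifts and such powers,
on the linear level, to prove a rigidity statement. The nonlinear approximation theorems of \cite{ForstnericH4} are
not needed.

In Sect.\ \ref{sec:lifts} we associate to the two twistor lifts a pair of line bundles $L_\pm$ whose product is
the canonical bundle of $M$. In Sect.\ \ref{sec:dbar} we use the homogeneous coordinates of one lift to turn a
section $h$ of the bundle of the other lift into four normal fields. In $\R^4$, their second variations add up to
$2\|\dibar h\|^2$. If the surface is stable and neither lift is horizontal, it follows that the $\dibar$-equation has
$L^2$ solutions in {\em both} bundles $L_\pm$. The product of two solutions gives a nonzero meromorphic $1$-form which is
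integrable at infinity. In Sect.\ \ref{sec:ends} we multiply this form by the powers of a boundary coordinate
and find that completeness forces all the resulting periods to vanish, a contradiction.

The complex form of the second variation is due to Micallef \cite{Micallef} (see also Micallef and Moore \cite{MM}).
Our test fields generalise those of \cite{Micallef}, which are cut-off projections of constant vectors.
The duality argument for solving the $\dibar$-equation is H\"ormander's \cite{Hormander}, and the use of
Stokes' theorem for integrable forms on a complete manifold is Gaffney's \cite{Gaffney}.
What is new is the passage to arbitrary sections of $L_\pm$ and the pairing of the two bundles.

We do not settle the question for all surfaces of infinite topological type. By Theorem \ref{th:general},
what remains is the following.

\begin{problem}
Is there a complete orientable stable minimal surface in $\R^4$ whose flux vectors span $\R^4$?
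Such a surface could have neither annular nor parabolic ends.
\end{problem}

\section{The two twistor lifts of a minimal surface}\label{sec:lifts}

In Sects.\ \ref{sec:lifts}--\ref{sec:ends}, $M$ is a Riemann surface and $f:M\to X$ is a conformal minimal immersion.
The material of this section is essentially classical (see \cite{Bryant,ES,Friedrich}). We derive the formulas
because the exact constants matter.

We regard $X$ as a hyperplane or as the unit sphere in $\R^5$. Let $e_0$ be its unit normal along $f$, so $e_0$ is
constant if $\kappa=0$ and $e_0=f$ if $\kappa=1$. We write $(\cdot,\cdot)$ for the complex bilinear extension of
the Euclidean product to $\C^5$, and $\langle\cdot,\cdot\rangle$ for hermitian products. A line subbundle of a trivial
hermitian bundle over $M$ is given the connection $\nabla$ obtained by orthogonal projection, and the holomorphic structure
with $\dibar=\nabla^{0,1}$.

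In a local holomorphic coordinate $z=x+iy$ the induced metric is $\lambda|dz|^2$, and $dA=\lambda\,dxdy$.
Conformality and minimality mean that
\begin{equation}\label{eq:minimal}
	(f_z,f_z)=0,\qquad f_{z\bar z}=-\tfrac12\kappa\lambda\, e_0 .
\end{equation}
Choose a local frame $(e_0,e_1,\ldots,e_4)\in SO(5)$ with $e_1=f_x/\sqrt\lambda$ and $e_2=f_y/\sqrt\lambda$, and set
\[
	t=\frac{e_1-ie_2}{\sqrt2},\qquad n_\pm=\frac{e_3\mp ie_4}{\sqrt2},\qquad a_\pm=(t_z,n_\pm).
\]
The vectors $t$ and $n_\pm$ span globally defined line bundles $T$ and $N_\pm$. The complexified normal bundle of $f$ in
$X$ is the orthogonal, parallel sum $N_+\oplus N_-$. Since $f_z=\sqrt{\lambda/2}\;t$, the bundle $T$ is the holomorphic tangent
bundle of $M$, and its dual is the canonical bundle $K_M$. From \eqref{eq:minimal} and $de_0=\kappa\,df$ we get
\begin{equation}\label{eq:structure}
\begin{aligned}
	t_z&\equiv a_+n_-+a_-n_+, &\qquad t_{\bar z}&\equiv-\kappa\sqrt{\lambda/2}\;e_0 &\quad&\pmod{t},\\
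	(n_\pm)_z&\equiv -a_\pm\,\bar t, & (n_\pm)_{\bar z}&\equiv-\bar a_\mp\, t &&\pmod{n_\pm}.
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{eq:B}
	|B|^2dA=4\bigl(|a_+|^2+|a_-|^2\bigr)\,dxdy.
\end{equation}
By the Codazzi equation, $B(\di_z,\di_z)\,dz^2=\sqrt{\lambda/2}\,(a_+n_-+a_-n_+)\,dz^2$ is a holomorphic section of
$K_M^2\otimes(N_+\oplus N_-)$. Hence each of $a_\pm$ either vanishes identically on $M$ or has a closed discrete zero set.
The surface is {\em superminimal} if $a_+\equiv0$ or $a_-\equiv0$.

Consider the isotropic planes $T\oplus N_\pm\subset\C^5$. By \eqref{eq:structure} we have, modulo $t\wedge n_\pm$,
\begin{equation}\label{eq:wedge}
	(t\wedge n_\pm)_z\equiv a_\pm\bigl(n_\mp\wedge n_\pm-t\wedge\bar t\,\bigr),\qquad
	(t\wedge n_\pm)_{\bar z}\equiv-\kappa\sqrt{\lambda/2}\;e_0\wedge n_\pm .
\end{equation}
If $\kappa=0$ and $a_\pm\equiv0$ for one of the signs, then the plane $E=T\oplus N_\pm\subset\C^4$ is constant.
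The operator equal to $i$ on $E$ and to $-i$ on $\overline E$ is then an orthogonal complex structure $J$ on $\R^4$ with
$Jf_z=if_z$. Thus, {\em a superminimal immersion into $\R^4$ is holomorphic.}

The space of isotropic planes in $\C^5$ is the twistor space $\CP^3$ of $S^4$. To make this explicit, let $\C^4$ be
the spin representation of $\Spin(5)=Sp(2)$. The spaces $\mathrm{Sym}^2\C^4\subset \C^4\otimes\C^4$ and $\Lambda^2\C^5$ both
realise the complexified adjoint representation, so we can identify them by an equivariant unitary isomorphism.
Rotating $(e_1,e_2)$ and $(e_3,e_4)$ by angles $\vartheta_1$ and $\vartheta_2$ multiplies $t$ by $e^{i\vartheta_1}$ and $n_\pm$ by
$e^{\pm i\vartheta_2}$. Let $\zeta_\pm\in\C^4$ be unit vectors of weight $(\vartheta_1\pm\vartheta_2)/2$ for the corresponding
maximal torus of $\Spin(5)$. Lift our frame locally to a map $G$ into $\Spin(5)$ and set $Z^\pm=G\zeta_\pm$.
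The weights $\vartheta_1\pm\vartheta_2$ of the adjoint representation are simple, so we can fix the phases of $\zeta_\pm$ such that
\begin{equation}\label{eq:veronese}
	Z^\pm\otimes Z^\pm=t\wedge n_\pm .
\end{equation}
The maps
\[
	F_\pm=[Z^\pm_1:Z^\pm_2:Z^\pm_3:Z^\pm_4]:M\to\CP^3
\]
are globally defined. For $X=S^4$ they are the two {\em twistor lifts} of $f$. The first expression in \eqref{eq:wedge}
is vertical and the second one is horizontal, so $F_\pm$ is horizontal precisely when $a_\pm\equiv0$.
This is the Bryant correspondence. For $X=\R^4$ the maps $F_\pm$ take values in two projective lines and are the fibre
components of the twistor lifts, that is, the two Gauss maps.

Let $\ell_\pm=\C Z^\pm\subset M\times\C^4$, and let $L_\pm=\ell_\pm^{-1}$ be the dual bundle.
The $j$-th coordinate function on $\C^4$ restricts to a section $\xi^\pm_j$ of $L_\pm$.
We denote by $\bar\xi^\pm_j=\overline{Z^\pm_j}\,Z^\pm$ the conjugate section of $\ell_\pm$.

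\begin{proposition}\label{prop:lifts}
There are unitary isomorphisms preserving the connections
\begin{equation}\label{eq:iso}
	L_+\otimes L_-\cong K_M,\qquad L_\mp\otimes \ell_\pm\cong N_\pm .
\end{equation}
Furthermore, with sums over $j=1,\ldots,4$, we have
\begin{equation}\label{eq:xi}
\begin{aligned}
	&\sum|\xi^\pm_j|^2=1, &\qquad &\sum\langle\nabla\xi^\pm_j,\xi^\pm_j\rangle=0,\\
	&\sum|\nabla_z\xi^\pm_j|^2=|a_\pm|^2, & &\sum|\nabla_{\bar z}\xi^\pm_j|^2=\tfrac14\kappa\lambda .
\end{aligned}
\end{equation}
In particular, the sections $\xi_j^\pm$ are holomorphic if $\kappa=0$.
\end{proposition}

\begin{proof}
A change of the lifted frame multiplies $Z^\pm$ by $e^{i(\vartheta_1\pm\vartheta_2)/2}$. Hence, the assignments
$Z^+\otimes Z^-\mapsto t$ and $(Z^\mp)^{*}\otimes Z^\pm\mapsto n_\pm$ define global unitary isomorphisms
$\ell_+\otimes\ell_-\cong T$ and $L_\mp\otimes\ell_\pm\cong N_\pm$. They preserve the connections, since
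\eqref{eq:veronese} and $n_-=\bar n_+$ give
\[
	2\langle dZ^\pm,Z^\pm\rangle=\langle dt,t\rangle\pm\langle dn_+,n_+\rangle .
\]
This proves \eqref{eq:iso}.

Fix a sign and write $Z=Z^\pm$. For $Y\in\{\di_z,\di_{\bar z}\}$ let $Z'$ be the component of $Y(Z)$ orthogonal to $Z$.
In the dual unit frame $Z^*$ we have $\xi_j=Z_jZ^*$ and $\nabla_Y\xi_j=Z'_jZ^*$. This gives the first line of \eqref{eq:xi},
and also $\sum|\nabla_Y\xi_j|^2=|Z'|^2$. The component of $Y(Z\otimes Z)$ orthogonal to $Z\otimes Z$ is
$Z'\otimes Z+Z\otimes Z'$, of squared norm $2|Z'|^2$. By \eqref{eq:wedge} and \eqref{eq:veronese}, this number equals
$2|a_\pm|^2$ for $Y=\di_z$ and $\kappa\lambda/2$ for $Y=\di_{\bar z}$.
\end{proof}

\section{Stability and the $\dibar$-equation}\label{sec:dbar}

In this section we show that stability gives $L^2$ solutions of the $\dibar$-equation in both bundles $L_\pm$;
see Proposition \ref{prop:solve}. Completeness plays no role here.

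We denote by $\|\cdot\|$ the $L^2$ norm with respect to $dA$, so that
$\|\dibar h\|^2=2\int|\nabla_{\bar z}h|^2dxdy$. We extend $Q$ to a hermitian form on compactly supported sections of
$N_+\oplus N_-$. Since $Q(s)=Q(\Re s)+Q(\Im s)$, the extension is nonnegative wherever $f$ is stable.

Let $s=\sigma_+n_++\sigma_-n_-$, and denote by $\top$ the component tangent to the surface. Then \eqref{eq:Q} reads
\[
	Q(s)=2\int\Bigl(|\nabla_zs|^2+|\nabla_{\bar z}s|^2-|s_z^\top|^2-|s_{\bar z}^\top|^2-\kappa\lambda|s|^2\Bigr)dxdy.
\]
As a compactly supported map into $\C^5$, $s$ satisfies $\int|s_z|^2dxdy=\int|s_{\bar z}|^2dxdy$.
By \eqref{eq:structure}, its derivatives have no component along $e_0$, and
$s_z^\top=-(a_+\sigma_++a_-\sigma_-)\bar t$. We obtain Micallef's form of the second variation:
\begin{equation}\label{eq:Q2}
	Q(s)=4\int\Bigl(|\nabla_{\bar z}s|^2-|a_+\sigma_++a_-\sigma_-|^2-\tfrac12\kappa\lambda|s|^2\Bigr)dxdy.
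\end{equation}
If $s$ is a section of $N_\pm$ and $s'$ is a section of $N_\mp$, then only the middle term contributes to $Q(s,s')$. Thus
\begin{equation}\label{eq:cross}
	Q(s,s')=\int\langle\Psi_\pm s,s'\rangle\,dA,\qquad
	\Psi_\pm n_\pm=-4\lambda^{-1}a_\pm\bar a_\mp\, n_\mp .
\end{equation}
The bundle maps $\Psi_\pm:N_\pm\to N_\mp$ are isomorphisms wherever $a_+a_-\ne0$.

The following identity is the basis of the paper.

\begin{lemma}\label{lem:trace}
Let $h$ be a smooth compactly supported section of $L_\mp$. The sections $s_j=h\otimes\bar\xi^\pm_j$ of $N_\pm$ satisfy
\begin{equation}\label{eq:trace}
	\sum_{j=1}^4Q(s_j)=2\|\dibar h\|^2-2\kappa\|h\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The section $\nabla_{\bar z}\bar\xi_j^\pm$ is the conjugate of $\nabla_z\xi_j^\pm$. Hence \eqref{eq:xi} gives
\[
	\sum|s_j|^2=|h|^2,\qquad \sum|\nabla_{\bar z}s_j|^2=|\nabla_{\bar z}h|^2+|a_\pm|^2|h|^2 .
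\]
The middle term of \eqref{eq:Q2} contributes $-|a_\pm|^2|h|^2$ to the sum, so the terms containing $a_\pm$ cancel.
\end{proof}

We shall say that $f$ is {\em admissible} if either $X=S^4$, or $X=\R^4$ and $f$ is not holomorphic.
Put $\Sigma=\varnothing$ in the first case and $\Sigma=\{a_+a_-=0\}$ in the second one.
By Sect.\ \ref{sec:lifts}, $\Sigma$ is a closed discrete subset of $M$.

\begin{lemma}\label{lem:estimate}
Assume that $f$ is admissible and stable on an open set $U\subset M$. Let $L$ be either of the bundles $L_\pm$.
For every smooth section $\varphi$ of $L$ with compact support in $U\setminus\Sigma$ there is a constant $C$ such that
\begin{equation}\label{eq:estimate}
	\Bigl|\int_U\langle h,\varphi\rangle\,dA\Bigr|\le C\,\|\dibar h\|
\end{equation}
holds for all smooth sections $h$ of $L$ with compact support in $U$.
\end{lemma}

\begin{proof}
Let $L=L_\mp$ and $s_j=h\otimes\bar\xi_j^\pm$. If $\kappa=1$, then stability and \eqref{eq:trace} give
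\begin{equation}\label{eq:gap}
	\|h\|\le\|\dibar h\|,
\end{equation}
and \eqref{eq:estimate} follows.

Let $\kappa=0$. Since $\Psi_\pm$ is invertible on the support of $\varphi$, there are smooth sections $s'_j$ of $N_\mp$,
with compact support in $U\setminus\Sigma$, such that $\Psi_\pm^*s_j'=\varphi\otimes\bar\xi^\pm_j$. They do not depend on $h$.
By \eqref{eq:cross} and \eqref{eq:xi},
\[
	\sum_j Q(s_j,s_j')=\int_U\sum_j\bigl\langle h\otimes\bar\xi^\pm_j,\varphi\otimes\bar\xi^\pm_j\bigr\rangle\,dA
	=\int_U\langle h,\varphi\rangle\,dA .
\]
The form $Q$ is nonnegative on sections supported in $U$, so it satisfies the Cauchy-Schwarz inequality.
Together with \eqref{eq:trace} this gives \eqref{eq:estimate} with $C^2=2\sum_jQ(s'_j)$.
\end{proof}

By \eqref{eq:iso}, the bundles $L_+$ and $L_-$ are Serre dual to each other. Hence, the estimate in one of them
is an existence theorem in the other one.

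\begin{proposition}\label{prop:solve}
Assume that $f$ is admissible and stable on an open set $U\subset M$. The following hold for both choices of sign.
\begin{enumerate}[\rm (a)]
\item For every smooth $L_\pm$-valued $(0,1)$-form $\psi$ with compact support in $U\setminus\Sigma$ there is a smooth
section $w$ of $L_\pm$ on $U$ with $\dibar w=\psi$ and $\int_U|w|^2dA<\infty$.
\item For every point $p\in U\setminus\Sigma$ there is a meromorphic section $w^\pm_p$ of $L_\pm$ on $U$ which has a simple
pole at $p$, has no other poles, and is square integrable on the complement of any neighbourhood of $p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $h$ be a smooth section of $L_\mp$ with compact support in $U$. The product $h\psi$ is a $K_M$-valued $(0,1)$-form,
that is, a $2$-form. It equals $\langle h,\varphi\rangle dA$ for a smooth section $\varphi$ of $L_\mp$ which is independent
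of $h$ and has the same support as $\psi$. By Lemma \ref{lem:estimate},
\[
	\dibar h\longmapsto-\int_U h\psi
\]
is a well defined bounded linear functional on a subspace of the Hilbert space of $L_\mp$-valued $(0,1)$-forms of class
$L^2$ on $U$. Since $L_+\otimes L_-\cong K_M$ is an isometry, the dual of this Hilbert space is the space of $L^2$
sections $w$ of $L_\pm$, acting by $\beta\mapsto\int_U w\beta$. The Hahn-Banach theorem thus provides $w\in L^2$ with
$\int_U w\,\dibar h=-\int_U h\psi$ for all $h$. This means that $\dibar w=\psi$ in the sense of distributions,
and $w$ is smooth by elliptic regularity. This proves (a).

For (b), choose a coordinate disc in $U\setminus\Sigma$ with coordinate $z$ centred at $p$, a holomorphic frame $e$ of $L_\pm$
on it, and a smooth function $\chi$ with compact support in the disc which equals $1$ near $p$.
Apply (a) to $\psi=z^{-1}e\,\dibar\chi$ and take $w_p^\pm=\chi z^{-1}e-w$.
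\end{proof}

\section{The ends of a complete stable surface}\label{sec:ends}

From now on we assume that $f$ is complete and $M$ is open. Completeness provides smooth compactly supported functions
$\chi_n:M\to[0,1]$ such that
\begin{equation}\label{eq:cutoff}
	\chi_n=1\ \text{on}\ \{\rho\le n\},\qquad \chi_n=0\ \text{on}\ \{\rho\ge3n\},\qquad |d\chi_n|\le 1/n .
\end{equation}

We also recall that {\em every end has infinite area}. Indeed, let $A(r)$ be the area of the geodesic disc of radius $r$
about a point $p\in M$, and let $u=|f-f(p)|^2$. On this disc we have $\Delta u=4-2\kappa u\ge4-2r^2$ and $|du|\le2r$.
Hence $(4-2r^2)A(r)\le2rA'(r)$ for almost every $r$, which gives $A(1)\ge\pi e^{-1/2}$. An end contains infinitely many
pairwise disjoint discs of radius $1$.

Every annular end $U$ is conformally equivalent to
\begin{equation}\label{eq:annulus}
	\{z\in\C:1<|z|<R\},\qquad 1<R\le\infty,
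\end{equation}
where $|z|\to R$ corresponds to leaving all compact subsets of $M$. We call $U$ a {\em border} if $R<\infty$ and a
{\em puncture} if $R=\infty$. A puncture is a parabolic end, as is seen by using logarithmic cut-off functions.

The next result is the main step in the proof of Theorems \ref{th:main} and \ref{th:index}.

\begin{proposition}\label{prop:end}
Assume that $f$ is admissible and stable on an annular end $U$. Then $X=\R^4$, the end $U$ is a puncture,
and $\int_U|B|^2dA<\infty$.
\end{proposition}

\begin{proof}
We identify $U$ with \eqref{eq:annulus}. Pick a point $p\in U\setminus\Sigma$ and a number $r$ with $|p|<r<R$.
The set $U_r=\{r\le|z|<R\}$ is closed in $M$. Let $w^\pm=w_p^\pm$ be the sections in Proposition \ref{prop:solve}(b).

{\em Step 1: $U$ is not a border.}
The product $W=w^+w^-$ is a meromorphic $1$-form on $U$ whose only pole is a double pole at $p$.
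By the Cauchy-Schwarz inequality,
\[
	\int_{U_r}|W|\,dA=\int_{U_r}|w^+|\,|w^-|\,dA<\infty .
\]
Suppose that $R<\infty$. For every $k\in\Z$ the function $z^k$ is bounded on $U_r$, and $z^kW$ is a closed form there.
If $n$ is so large that $\chi_n=1$ on $\{|z|=r\}$, then Stokes' theorem and \eqref{eq:cutoff} give
\[
	\Bigl|\int_{|z|=r}z^kW\Bigr|=\Bigl|\int_{U_r}d\chi_n\wedge z^kW\Bigr|
	\le\frac1n\,\sup_{U_r}|z^k|\int_{U_r}|W|\,dA .
\]
Letting $n\to\infty$, we see that all Laurent coefficients of $W/dz$ on the annulus $\{|p|<|z|<R\}$ vanish.
Hence $W\equiv0$ on $U$, which is absurd since $W$ has a pole at $p$. Thus $U$ is a puncture.

{\em Step 2: $X$ is not the sphere.}
Suppose that $\kappa=1$, and let $\theta$ be a smooth real function with compact support in $U$.
Apply \eqref{eq:gap} to $h=\theta\xi^+_j$ and sum the squares over $j$. By \eqref{eq:xi} we get
$\|\theta\|^2\le\frac12\|d\theta\|^2+\frac12\|\theta\|^2$, that is,
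\[
	\int_U\theta^2dA\le\int_U|d\theta|^2dA .
\]
Take $\theta=\eta\theta_n$, where $\theta_n$ is as in \eqref{eq:parabolic} and $\eta$ is a fixed smooth function
which equals $1$ on $U_r$ and has support in $U$. The right hand side stays bounded as $n\to\infty$,
so $U_r$ has finite area, a contradiction.

{\em Step 3: the total curvature is finite.}
We now know that $\kappa=0$, so the sections $\xi_j^\pm$ are holomorphic. The products $\omega_j=w^\mp\xi^\pm_j$ are
holomorphic $1$-forms on $U_r$ with $\sum|\omega_j|^2=|w^\mp|^2$. Thus they are square integrable, a condition which is
conformally invariant for $1$-forms. It follows that they extend holomorphically across the puncture.
They do not all vanish identically, so
\[
	F_\pm=[\omega_1:\omega_2:\omega_3:\omega_4]
\]
extends to a holomorphic map $U_r\cup\{\infty\}\to\CP^3$. By the proof of Proposition \ref{prop:lifts},
$|a_\pm|^2dxdy$ is a constant multiple of the pullback of the Fubini-Study form by $F_\pm$.
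Its integral over $U_r$ is therefore finite for both signs. We conclude by \eqref{eq:B}, since $U\setminus U_r$ is relatively
compact in $M$.
\end{proof}

When $f$ is stable on all of $M$, Lemma \ref{lem:estimate} also gives a vanishing theorem.

\begin{lemma}\label{lem:vanishing}
Assume that $f$ is admissible and stable. Let $h$ be a holomorphic section of $L_+$ on $M$. If there are smooth compactly
supported sections $h_n$ converging to $h$ uniformly on compacts such that $\|\dibar h_n\|\to0$, then $h\equiv0$.
\end{lemma}

\begin{proof}
Applying \eqref{eq:estimate} to $h_n$ and passing to the limit, we get $\int\langle h,\varphi\rangle dA=0$ for
every $\varphi$ with compact support in $M\setminus\Sigma$. This set is dense in $M$.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
Assume that $f$ is not holomorphic, so it is admissible. We show that each of the four conditions leads to a contradiction.

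{\em Condition} (b). Let $U$ be a parabolic end, and let $\theta_n$ be as in \eqref{eq:parabolic}.
Choose a smooth function $\eta:M\to[0,1]$ which vanishes outside $U$ and equals $1$ on $U$ outside a compact set.
Since $\Sigma$ is closed and discrete, we can arrange that $d\eta$ has compact support in $M\setminus\Sigma$: let $\eta$ pass
from $0$ to $1$ in a thin band, parallel to the boundary of $U$, which avoids $\Sigma$. (If $U=M$, take $\eta=1$.)

Fix $j\in\{1,\ldots,4\}$. As $\xi_j^+$ is holomorphic, the form $\psi=\dibar(\eta\xi_j^+)=\xi_j^+\dibar\eta$ has compact support in
$M\setminus\Sigma$. Proposition \ref{prop:solve}(a) gives a square integrable section $w$ of $L_+$ on $M$ with $\dibar w=\psi$.
Then $h=\eta\xi^+_j-w$ is holomorphic, and it is the locally uniform limit of the compactly supported sections
\[
	h_n=\theta_n\eta\,\xi_j^+-\chi_nw .
\]
For large $n$ we have $\theta_n=\chi_n=1$ on the support of $\psi$, and hence
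$\dibar h_n=\eta\,\xi^+_j\,\dibar\theta_n-w\,\dibar\chi_n$. Since $|\xi_j^+|\le1$, it follows that
\[
	\|\dibar h_n\|\le\Bigl(\int_U|d\theta_n|^2dA\Bigr)^{1/2}+\frac1n\|w\|\longrightarrow0 .
\]
By Lemma \ref{lem:vanishing} we have $h\equiv 0$, so $\eta\xi^+_j=w$ is square integrable. Summing over $j$ gives
$\int_M\eta^2dA<\infty$. This is impossible because $U$ has infinite area.

{\em Condition} (a). By Proposition \ref{prop:end}, an annular end is a puncture. Hence it is parabolic,
and we are in case (b).

{\em Condition} (c). Let $\phi$ be a holomorphic function on $M$ of at most linear growth. Pick $p\in M\setminus\Sigma$ and
let $w_p^+$ be given by Proposition \ref{prop:solve}(b) with $U=M$. The section $h=(\phi-\phi(p))\,w_p^+$ is holomorphic on
all of $M$, and $|h|/(1+\rho)$ is square integrable. On the support of $d\chi_n$ we have $n\le\rho$ and $1+\rho\le4n$, so
\[
	\|\dibar(\chi_nh)\|^2\le16\int_{\{\rho\ge n\}}\frac{|h|^2}{(1+\rho)^2}\,dA\longrightarrow0 .
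\]
Lemma \ref{lem:vanishing} shows that $h\equiv0$. Since $w_p^+\not\equiv0$, the function $\phi$ is constant.

{\em Condition} (d). Let $c\in\R^4$ be a unit vector orthogonal to all flux vectors. The harmonic function $u=(c,f)$ then has a
single valued conjugate $u^*$. The holomorphic function $u+iu^*$ has at most linear growth, because $|du^*|=|du|\le1$.
By case (c) it is constant, so $f(M)$ lies in an affine hyperplane. Variations within this hyperplane show that $f$ is a
complete orientable stable minimal surface in $\R^3$, hence a plane by \cite{dCP,FCS,Pogorelov}.
But an oriented plane is a complex line for a suitable orthogonal complex structure, a contradiction.

Conversely, if $f$ is holomorphic with respect to $J$, then one of its complex coordinates is a nonconstant holomorphic
function of at most linear growth. The form $d^cf=-J\,df$ is exact, so all flux vectors vanish.
\end{proof}

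\begin{proof}[Proof of Theorem \ref{th:main}]
An open surface of finite topological type has an annular end, so Theorem \ref{th:general}(a) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In case (i), the space of ends is a nonempty compact metrisable space which is at most countable, so it has an isolated point.
As the genus is finite, this point is represented by an annular end (see Richards \cite{Richards}), and
Theorem \ref{th:general}(a) applies.

In case (ii), let $\tilde f:\widetilde M\to\R^4$ be the lift of $f$ to the universal covering. It is complete, and we claim
that it is stable. Let $s$ be a normal field of $\tilde f$ with compact support $S$. Only finitely many nontrivial deck
transformations $\gamma$ satisfy $\gamma(S)\cap S\ne\varnothing$. The fundamental group of an open surface is free, hence residually
finite, so it has a subgroup of finite index containing none of these $\gamma$. The set $S$ projects injectively to the
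corresponding finite covering of $M$, and therefore $Q(s)\ge0$. By Theorem \ref{th:main} the map $\tilde f$ is holomorphic,
and hence so is $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:index}]
Assume that $f$ has finite index and $M$ is not compact. Then $f$ is stable outside a compact set. Otherwise there would be
infinitely many normal fields with pairwise disjoint compact supports and $Q<0$, and these are mutually $Q$-orthogonal.
As $M$ has finite topological type, the complement of a suitable larger compact set consists of finitely many annular ends
$U_1,\ldots,U_m$, and $f$ is stable on each of them.

Let $\widehat M=M$ if $M$ is orientable, and let $\widehat M$ be its orientable double covering otherwise.
Give $\widehat M$ the complex structure for which the lift $\hat f$ of $f$ is conformal. Each $U_i$ lifts diffeomorphically to an
annular end of $\widehat M$ on which $\hat f$ is stable. If $X=S^4$, this contradicts Proposition \ref{prop:end}.
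Let $X=\R^4$. If $\hat f$ is holomorphic with respect to $J$, then the tangent planes of $f$ are $J$-invariant, so $M$ is
orientable and $f$ is holomorphic. If $\hat f$ is not holomorphic, then Proposition \ref{prop:end} shows that every $U_i$ has finite total
curvature, and hence so does $M$.

Conversely, compact minimal surfaces have finite index by ellipticity, and complex curves in $\C^2$ are stable.
A complete orientable minimal surface of finite total curvature in $\R^n$ has finite index by Nayatani \cite{Nayatani}.
The nonorientable case follows, since the index of $f$ does not exceed that of $\hat f$.
\end{proof}

\end{document}
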